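\documentclass[11pt,a4paper]{amsart}

\newcommand{\G}{\Gamma}
\newcommand{\Si}{\Sigma}
\newcommand{\e}{\varepsilon}
\newcommand{\ovr}[1]{\overline{#1}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}{Question}

\title{Geodetic Groups Are Plain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section{Introduction}

Duncan and Gilman~\cite{DG} describe hyperbolicity in terms of a regular
combing with context--free multiplication table. They ask whether each
element can be given just one representative, and they observe that a
hyperbolic group has a preferred combing, its geodesics. For monoids
uniqueness may be impossible~\cite{CM}, while for groups it can always be
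achieved by discarding some geodesics. We determine the groups for which
nothing need be discarded.

A group is plain if it is a free product of finitely many finite and
infinite cyclic groups. In 1997 Shapiro~\cite{Sh} asked whether a group
with a locally finite Cayley graph in which geodesics are unique must be
plain. Papasoglu~\cite{Pa} proved that such a group is virtually free if
it is hyperbolic, and Elder, Gardam, Piggott, Spriano and
Townsend~\cite{EGPST} removed that hypothesis. We show that the answer to
Shapiro's question is yes (Theorem~\ref{main}). The new ingredient is a
bound on the diameter of a 2--connected graph with unique geodesics in
terms of its longest isometric cycle (Theorem~\ref{diameter}). Elder and
Piggott~\cite{EP1} obtained such a bound for cycles of length at most
five.

We also settle the conjecture, made by Madlener and Otto in
1987~\cite{MO1}, that a group is plain if its word problem is solved by a
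finite convergent length--reducing rewriting system. For monadic systems
this is Gilman's conjecture~\cite{Gi}, proved by Eisenberg and
Piggott~\cite{EiP}; further partial results are in~\cite{EP1,EP2}. The
conjecture is true when the generators are closed under inverses
(Theorem~\ref{main}). For semigroup generators, as used in~\cite{DG}, it
is false: Example~\ref{counter} is a counterexample with nine rules. Up to
a free factor of finite rank, the groups with such systems are exactly the
finitely generated virtually free groups in which no element of infinite
order commutes with a nontrivial element of finite order
(Theorem~\ref{stable}).

\section{Background}

This section fixes terminology and states the results we quote.
See~\cite{BO} for rewriting systems and~\cite{Se} for groups acting on
trees.

\subsection{Graphs}

Until Section~\ref{directed} graphs are connected, simple and undirected.
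A path is a sequence of vertices $x_0x_1\cdots x_k$ in which consecutive
terms are adjacent. It is reduced if $x_{i-1}\ne x_{i+1}$ for $0<i<k$. A
graph is \emph{geodetic} if any two vertices $x,y$ are joined by exactly
one geodesic. That geodesic is written $[x,y]$, and its length is
$d(x,y)$. Juxtaposition denotes concatenation. Thus $z[x,y]$ is the path
which starts at a neighbor $z$ of $x$ and then follows $[x,y]$.

A block is a maximal connected subgraph without a cut vertex of its own. A
geodesic between two vertices of a block stays in that block. A cycle is
\emph{isometric} if distances measured along it agree with distances in
the graph. A graph is quasi--transitive if its automorphism group has
finitely many orbits of vertices.

\begin{theorem}[\cite{EGPST}]\label{quasitree}
A locally finite quasi--transitive geodetic graph is quasi--isometric to a
tree.
\end{theorem}

Such a graph is Gromov hyperbolic, so its isometric cycles have bounded
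length. We need only this consequence.

\subsection{Rewriting Systems}\label{rewriting}

By a \emph{Church--Rosser system} we mean a finite set of rules $u\to v$
over a finite alphabet $\Si$, with $|u|>|v|$, such that each word reduces
to only one irreducible word. The last condition holds provided that,
whenever two lefthand sides overlap or one contains the other, the two
ways of rewriting their union have a common descendant. The system
presents the monoid with generators $\Si$ and relations $u=v$. Each
element has a unique shortest representative, namely its irreducible one.
A system presenting a group is \emph{inverse--closed} if the inverse of
each letter is represented by a letter.

\begin{theorem}[\cite{Di,MO2}]\label{necessary}
A group presented by a Church--Rosser system is virtually free, and any
two commuting elements of it generate a finite or infinite cyclic
subgroup.
\end{theorem}

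\subsection{Combings}\label{combings}

Let $w\mapsto\ovr w$ be a homomorphism from $\Si^*$ onto a group $G$, and
let $w^r$ be the reverse of $w$. Following~\cite{DG}, a regular language
$R$ mapping onto $G$ is the combing of a hyperbolic structure if
\[
\{u\#v\#w^r \mid u,v,w\in R \text{ and } \ovr u\,\ovr v=\ovr w\}
\]
is context--free. The structure has uniqueness if $R$ maps bijectively.

If $G$ is virtually free, its word problem is context--free~\cite{MS}, and
the language above is the image of the word problem under a rational
transduction. So any regular $R$ mapping onto $G$ will do. In particular
the shortest words of a Church--Rosser system for a group form a
hyperbolic structure with uniqueness.

\subsection{Plain Groups}\label{plain}

A plain group has an inverse--closed Church--Rosser system. The letters
are the nontrivial elements of the finite factors, together with the
generators of the infinite factors and their inverses. The rules cancel
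inverse pairs and multiply within the finite factors.

In a plain group two finite subgroups with nontrivial intersection
generate a finite subgroup. Indeed each of them fixes a vertex of the
Bass--Serre tree, and a nontrivial element fixes at most one vertex.

Our Cayley graphs are taken with respect to finite generating sets. The
following lemma is standard.

\begin{lemma}\label{blocks}
If the blocks of a Cayley graph of $G$ are finite, then $G$ is plain.
\end{lemma}

\begin{proof}
Join each element of $G$ to the blocks which contain it. The result is a
tree on which $G$ acts with finitely many orbits. Stabilizers of edges and
of elements of $G$ are trivial. The stabilizer of a block is finite,
because it permutes the vertices of that block freely. By Bass--Serre
theory $G$ is plain.
\end{proof}

\section{Definitions and Initial Results}

Throughout this section $\G$ is a geodetic graph. An isometric cycle in
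$\G$ has odd length, since opposite vertices of an even one would be
joined by two geodesics.

\begin{definition}
An isometric cycle $C$ of length $2n+1$ has \emph{radius} $n$. The edge
\emph{opposite} a vertex $b$ of $C$ is the edge $pp'$ of $C$ with
$d(b,p)=d(b,p')=n$. A path is \emph{cyclic} if it is an arc of some
isometric cycle.
\end{definition}

An arc of $C$ is a geodesic exactly when its length is at most $n$. By
uniqueness $C$ contains the geodesic between any two of its vertices.
Subpaths of cyclic paths are cyclic.

The first lemma goes back to Stemple~\cite{St}. It and the next are
familiar in this subject (compare~\cite{EP1,EP2}); we include their short
proofs.

\begin{lemma}\label{level}
Let $pp'$ be an edge with $d(x,p)=d(x,p')$, and let $c$ be the last vertex
common to $[x,p]$ and $[x,p']$. Then $[c,p]$, $pp'$ and $[p',c]$ form an
isometric cycle of radius $d(c,p)$.
\end{lemma}

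\begin{proof}
Put $n=d(c,p)$. The three paths form a cycle $v_0,\ldots,v_{2n}$, indexed
modulo $2n+1$, with $v_0=c$. Both arcs of length $n$ starting at $v_0$ are
geodesics. It suffices to show that $v_1$ inherits this property, for then
every $v_i$ does.

If $d(v_1,v_{n+1})<n$, there is a second geodesic from $v_0$ to $v_{n+1}$,
passing through $v_1$. Hence $v_1\cdots v_nv_{n+1}$ is a geodesic. If
$d(v_1,v_{n+2})<n$, there is a second geodesic from $v_1$ to $v_{n+1}$,
arriving from $v_{n+2}$. Hence $v_1v_0\cdots v_{n+2}$ is a geodesic too.
\end{proof}

\begin{lemma}\label{local}
A reduced path is a geodesic if all its cyclic subpaths are geodesics.
\end{lemma}

\begin{proof}
Let $x_0\cdots x_k$ be a minimal subpath which is not a geodesic. Then
$k\ge2$, and $d(x_0,x_k)$ is $k-2$ or $k-1$. In the first case uniqueness
of $[x_0,x_{k-1}]$ forces $x_k=x_{k-2}$, which is impossible in a reduced
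path. So $d(x_0,x_k)=d(x_0,x_{k-1})$. Since $d(x_1,x_k)=k-1$, the vertex
$x_1$ is not on $[x_0,x_k]$. By Lemma~\ref{level} the subpath is cyclic.
\end{proof}

Next we examine a geodesic which runs halfway round one cycle and ends by
running halfway round another.

\begin{lemma}\label{four}
Let $C$ and $D$ be isometric cycles of radii $m$ and $n$. Let $pp'$ be the
edge of $C$ opposite $b\in C$, and let $qq'$ be the edge of $D$ opposite
$a\in D$. Suppose that $p,a,b,q$ occur in this order on $[p,q]$, with
$p\ne a$ and $b\ne q$. We allow $a=b$. Then
\[
[p',q]=[p',b][b,q],\qquad [p,q']=[p,a][a,q'],
\]
and the four distances from $p$ or $p'$ to $q$ or $q'$ are all equal to
$m+n-d(a,b)$.
\end{lemma}

\begin{proof}
Put $\ell=d(p,q)=m+n-d(a,b)$. The second vertex of $[p,q]$ lies on
$[p,b]$, so it is not $p'$. By uniqueness $d(p',q)\ge\ell$. The path
$[p',b][b,q]$ has length $\ell$ and is therefore $[p',q]$. The formula for
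$[p,q']$ follows symmetrically.

As $p\ne a$, the second vertex of $[p,q']$ is not $p'$ either, whence
$d(p',q')\ge\ell$. If $d(p',q')=\ell+1$, then $p'[p,q']$ and $[p',q]q'$
are both geodesics. They are distinct, because the second vertex of the
latter lies on $[p',b]$ and so is not $p$. Thus $d(p',q')=\ell$.
\end{proof}

\begin{lemma}\label{exchange}
Let $b$ be a vertex of an isometric cycle $C$, with opposite edge $pp'$.
Let $x$ and $z$ be the neighbors of $b$ on $[b,p]$ and $[b,p']$
respectively. Suppose that $y\ne b$ and that $[p,b][b,y]$ is a geodesic.
If $z[b,y]$ is cyclic, then so is $x[b,y]$.
\end{lemma}

\begin{proof}
Let $D$ be an isometric cycle containing the arc $z[b,y]$. Name the edge
$qq'$ of $D$ opposite $b$ so that $y\in[b,q]$ and $z\in[b,q']$. Let $m$
and $n$ be the radii of $C$ and $D$.

Assume $x[b,y]$ is not cyclic. Then each cyclic subpath of the reduced
path $[p,b][b,q]$ lies in $[p,y]$ or in $[b,q]$. By Lemma~\ref{local} the
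whole path is a geodesic. Lemma~\ref{four} with $a=b$ gives
$d(p',q')=m+n$. But $[b,p']$ and $[b,q']$ both pass through $z$, so
$d(p',q')\le m+n-2$, a contradiction.
\end{proof}

\begin{lemma}\label{link}
If distinct neighbors $x,y$ of $b$ are joined by a path avoiding $b$, then
$xby$ is cyclic.
\end{lemma}

\begin{proof}
For neighbors of $b$ write $x\sim y$ if $x=y$ or $xby$ is cyclic. We claim
that this relation is transitive. Suppose $x\sim z\sim y$ but
$x\not\sim y$; then $x,y,z$ are distinct. Take an isometric cycle
containing $xbz$, and define $p$ as in Lemma~\ref{exchange}. The reduced
path $[p,b]y$ is a geodesic by Lemma~\ref{local}, since no cyclic subpath
contains $xby$. Now Lemma~\ref{exchange} shows $x\sim y$, and this
contradiction proves the claim.

For $u\ne b$ let $\beta(u)$ be the second vertex of $[b,u]$. Let $u,u'$ be
adjacent and different from $b$. If $d(b,u)\ne d(b,u')$, one of the
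geodesics $[b,u]$, $[b,u']$ extends the other, and $\beta(u)=\beta(u')$.
Otherwise $\beta(u)\sim\beta(u')$ by Lemma~\ref{level}. Following the
given path we obtain $x=\beta(x)\sim\beta(y)=y$.
\end{proof}

\begin{example}\label{tetra}
Longer geodesics in a block need not be cyclic. Replace each edge of the
complete graph on four vertices by a path of length three. The result is a
geodetic block whose isometric cycles are the four subdivided triangles.
They have radius four, while interior vertices of opposite edges are at
distance five.
\end{example}

\section{Geometry}

By Lemma~\ref{link} a geodesic in a block is covered by a chain of
overlapping isometric cycles. We will carry a cycle along this chain and
show that it must grow. Each step rests on the next lemma, whose proof
finds a subdivided tetrahedron like that of Example~\ref{tetra}.

\begin{lemma}\label{grow}
In the situation of Lemma~\ref{four} suppose $s=d(a,b)\ge1$. Let $z$ be
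the neighbor of $b$ on $[b,p']$. Then $z[b,q]$ is an arc of an isometric
cycle of radius at least $m+n-2s+1$.
\end{lemma}

\begin{proof}
Let $c$ be the last vertex common to $[p',q]$ and $[p',q']$. Let $c'$ be
the last vertex common to $[q',p]$ and $[q',p']$.

If $b$ were on $[p',q']$, Lemma~\ref{four} would give $d(b,q')=n-s$. But
the two arcs of $D$ from $b$ to $q'$ have lengths $n-s+1$ and $n+s$. Hence
$c$ lies on $[p',b]$ and $c\ne b$. Symmetrically $c'$ lies on $[q',a]$ and
$c'\ne a$. Lemmas~\ref{level} and~\ref{four} supply two isometric cycles:
\begin{align*}
F,&\ \text{made of } [c,b][b,q],\ qq' \text{ and } [q',c];\\
E,&\ \text{made of } [c',a][a,p],\ pp' \text{ and } [p',c'].
\end{align*}
The cycle $F$ contains $z[b,q]$ and has radius $d(c,b)+n-s$. It remains to
prove $d(c,b)\ge m-s+1$, and for this we use $E$.

Let $a^+$ be the second vertex of $[a,b]$. It lies neither on $[a,p]$ nor
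on $[a,q']$. If $c'$ were in $C$, the geodesic $[p,a][a,c']$ would be an
arc of $C$ and would continue from $a$ to $a^+$. That is impossible, as
$[a,c']$ is part of $[a,q']$. Thus $c'\notin C$, and in particular
$c'\notin[p',c]$. Since $c$ and $c'$ both lie on $[p',q']$, it follows
that $c\in[p',c']$.

So $E$ contains $a$ and $c$, and hence contains $[a,c]$. The two neighbors
of $a$ in $E$ lie on $[a,p]$ and $[a,q']$, so the second vertex of $[a,c]$
is not $a^+$. Consequently the arc $[a,b][b,c]$ of $C$ is not a geodesic.
Its length $s+d(b,c)$ is therefore at least $m+1$.
\end{proof}

\begin{theorem}\label{diameter}
Let $\G$ be a geodetic graph whose isometric cycles have radius at most
$N$. Then every block of $\G$ has diameter at most $1+N(N-1)/2$.
\end{theorem}

\begin{proof}
Let $\gamma=x_0\cdots x_L$ be a geodesic in a block, with $L\ge2$. Write
$\gamma[i,j]$ for $x_i\cdots x_j$. By Lemma~\ref{link} each
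$\gamma[j-1,j+1]$ is cyclic.

A \emph{stage} is a quadruple $(z,i,j,C)$, where $1\le i<j\le L$ and $z$
is a neighbor of $x_i$, such that
\begin{enumerate}
\item[(a)] $z\gamma[i,L]$ is a geodesic;
\item[(b)] $C$ is an isometric cycle containing $z\gamma[i,j]$;
\item[(c)] if $j<L$, then $z\gamma[i,j+1]$ is not cyclic.
\end{enumerate}
Its \emph{excess} is the radius of $C$ minus $j-i$. By (a) and (b) the
excess is at least $1$. There is a first stage $(x_0,1,j,C)$, in which $j$
is the largest index with $\gamma[0,j]$ cyclic.

Given a stage $(z,i,j,C)$ with $j<L$, we construct a stage $(z',j,j',F)$
of greater excess. Let $\delta$ be the geodesic $z\gamma[i,L]$, with $z$
given the index $i-1$. Let $j'$ be the largest index for which
$\gamma[j-1,j']$ is cyclic; then $j'>j$. Let $h\ge i-1$ be the least index
for which $\delta[h,j']$ is cyclic. By (c) we have $i\le h\le j-1$. Thus
\begin{equation}\label{noncyclic}
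\text{neither } \delta[i-1,j+1] \text{ nor } \delta[h-1,j']
\text{ is cyclic.}
\end{equation}
Choose an isometric cycle $D$ containing $\gamma[h,j']$, and let $m$ and
$n$ be the radii of $C$ and $D$. Put $a=x_h$, $b=x_j$ and $s=j-h$. Name
the edge $pp'$ of $C$ opposite $b$ so that $[p,b]$ ends with
$\delta[i-1,j]$. Name the edge $qq'$ of $D$ opposite $a$ so that $[a,q]$
begins with $\gamma[h,j']$. Note that $p\ne a$ and $b\ne q$.

The path $[p,b][b,q]$ is reduced. A subpath which is not a geodesic lies
in none of $[p,b]$, $[a,q]$ and $\delta$. So it begins before $a$ and ends
after $b$, and it either begins before $z$ or ends after $x_{j'}$. Such a
subpath contains one of the paths in~\eqref{noncyclic} and is not cyclic.
By Lemma~\ref{local}, $[p,b][b,q]$ is a geodesic.

Now Lemma~\ref{grow} applies. Let $z'$ be the neighbor of $b$ on $[b,p']$.
We obtain an isometric cycle $F$ which contains $z'\gamma[j,j']$ and has
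radius at least $m+n-2s+1$. This gives (b) for $(z',j,j',F)$.

To check (a) consider the reduced path $[p,b]\gamma[j,L]$. A subpath which
is not a geodesic begins before $z$ and ends after $b$, so
by~\eqref{noncyclic} it is not cyclic. Hence the path is a geodesic. Its
second vertex is not $p'$, so $d(p',x_L)\ge d(p,x_L)$. It follows that
$[p',b]\gamma[j,L]$, which has the same length, is a geodesic too. It ends
with $z'\gamma[j,L]$.

To check (c) suppose that $j'<L$ and $z'\gamma[j,j'+1]$ is cyclic. We have
just seen that $[p,b]\gamma[j,j'+1]$ is a geodesic. Lemma~\ref{exchange}
then shows that $\gamma[j-1,j'+1]$ is cyclic, contrary to the choice of
$j'$.

Finally $n\ge j'-h=s+(j'-j)$ and $s\le j-i$. The excess of the new stage
is therefore at least
\[
(m+n-2s+1)-(j'-j)\ \ge\ m-s+1\ \ge\ m-(j-i)+1,
\]
which is one more than the old excess.

Repeat the construction until $j=L$. The $t$th stage has excess at least
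$t$, so it satisfies $1\le j-i\le N-t$. The intervals from $i$ to $j$ of
successive stages abut and together run from $1$ to $L$. Thus
$L\le 1+\sum_{t=1}^{N-1}(N-t)=1+N(N-1)/2$.
\end{proof}

For $N=2$ the bound is $2$, as in~\cite{EP1}.
Theorems~\ref{quasitree} and~\ref{diameter} together give the following.

\begin{corollary}\label{finite}
Every block of a locally finite quasi--transitive geodetic graph is
finite.
\end{corollary}

\begin{theorem}\label{main}
For a finitely generated group $G$ the following are equivalent.
\begin{enumerate}
\item $G$ is plain.
\item $G$ is presented by an inverse--closed Church--Rosser system.
\item For some finite set of generators closed under inverses, the
geodesic words form a hyperbolic structure with uniqueness.
\item Some Cayley graph of $G$ is geodetic.
\end{enumerate}
\end{theorem}

\begin{proof}
Section~\ref{plain} shows that (1) implies (2), and
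Section~\ref{combings} that (2) implies (3). Clearly (3) implies (4). By
Corollary~\ref{finite} and Lemma~\ref{blocks}, (4) implies (1).
\end{proof}

The passage from (2) to (1) does not need Theorem~\ref{quasitree}. In the
Cayley graph of an inverse--closed Church--Rosser system, take an arc of
length $n+1$ on an isometric cycle of radius $n$. Its label is reducible,
but the proper subwords of that label are not. So the label is the
lefthand side of a rule. This bounds $n$, and Theorem~\ref{diameter}
applies directly.

\section{Word Problems of Groups}\label{directed}

When the generators are not closed under inverses, words label directed
paths, and the preceding arguments fail. A directed edge can be subdivided
at will without creating new ties between paths. Equal subdivision of the
edges of a geodetic Cayley graph, which adds a free factor to the group,
has been used by Elder and Piggott to obtain new systems for plain groups.
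We subdivide edges unequally. All paths in this section are directed, and
$F_r$ is the free group of rank $r$.

\begin{definition}
A \emph{network} for a group $G$ is a strongly connected directed graph on
which $G$ acts, freely on vertices and with finitely many orbits of
vertices and edges. Its edges have $G$--invariant positive integer
lengths, and we require that
\begin{enumerate}
\item[(i)] there is exactly one shortest path from any vertex to any
other;
\item[(ii)] for some $K$, every path which is not shortest has a subpath
of at most $K$ edges which is not shortest.
\end{enumerate}
\end{definition}

By (ii) there is a finite set $\mathcal P$ of paths, none of them
shortest, such that every path which is not shortest contains a translate
of a member of $\mathcal P$.

\begin{lemma}\label{system}
Let $X$ be a network for $G$ with $r$ orbits of vertices and with all
edges of length $1$. Label each edge by its orbit. For each
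$P\in\mathcal P$ take the rule which replaces the label of $P$ by the
label of the shortest path with the same ends. These rules form a
Church--Rosser system presenting $G*F_{r-1}$.
\end{lemma}

\begin{proof}
Since $G$ acts freely, a nonempty path is determined up to translation by
its label. Applying a rule to the label of a path therefore yields the
label of a shorter path with the same ends. The process can stop only at
the label of the shortest path. If two lefthand sides overlap, or one
contains the other, their union is the label of a path. By (i) the two
ways of rewriting it have a common descendant. So the system is
Church--Rosser.

Each edge is the first edge of one closed path and the last edge of
another, and labels of closed paths reduce to the empty word $\e$. Thus
the monoid presented is a group $H$.

For each $g\in G$ and $P\in\mathcal P$ attach a 2--cell to $X$ along $gP$
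and the shortest path with the same ends. In the resulting complex $Y$
directed closed paths are null--homotopic. Hence the reverse of each edge
is homotopic to a directed path, and $Y$ is simply connected. As $G$ acts
freely, $Y/G$ has fundamental group $G$. Identifying the $r$ vertices of
$Y/G$ gives the presentation complex of $H$, so $H\cong G*F_{r-1}$.
\end{proof}

\begin{lemma}\label{subdivide}
Subdividing the edges of a network into edges of length $1$ produces a
network.
\end{lemma}

\begin{proof}
Let $X$ be the original network, and let $u,v$ be vertices of the
subdivision. A path from $u$ to $v$ which meets a vertex of $X$ has the
form $\alpha P\beta$ with $P$ a path in $X$. Here $\alpha$ is a proper
final part of an edge and is determined by $u$, while $\beta$ is a proper
initial part of an edge and is determined by $v$.

If $u$ and $v$ are interior to the same edge $e$ and $v$ does not precede
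$u$, the unique shortest path is the one inside $e$. In every other case
it is $\alpha P\beta$ with $P$ shortest. This proves (i).

It also shows that a path which is not shortest either contains a path of
$X$ which is not shortest, or has the form $\alpha P\beta$ in the
exceptional case above, with $P$ the shortest path from the end of $e$ to
its beginning. Paths of the second kind fall into finitely many orbits, so
(ii) holds.
\end{proof}

\begin{example}\label{counter}
Amalgamate two symmetric groups of degree three along a subgroup of order
two:
\[
G=\langle a,b,c\mid c^2,\ a^3,\ b^3,\ (ac)^2,\ (bc)^2\rangle
 =(\langle a\rangle*\langle b\rangle)\rtimes\langle c\rangle .
\]
The words over $\{a,b,c\}$ which avoid $cc$, $aa$, $aca$, $bb$ and $bcb$
are the words $c^{\epsilon_0}d_1c^{\epsilon_1}\cdots d_nc^{\epsilon_n}$
with $\epsilon_i\in\{0,1\}$ and with the $d_i$ alternating between $a$ and
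$b$. Moving the $c$'s to the right puts them in bijection with the normal
forms $d_1^{\pm1}\cdots d_n^{\pm1}c^\epsilon$ of $G$.

Give $a$ and $b$ length $3$ and $c$ length $1$. The five forbidden words
are equal in $G$ to the shorter words $\e$, $cac$, $c$, $cbc$ and $c$.
Hence the directed Cayley graph is a network. Subdivide it by writing
$a=a_1a_2a_3$ and $b=b_1b_2b_3$, so that there are five orbits of
vertices. The shortest word for $a^{-1}$ is $cac$, and likewise for $b$.
By Lemma~\ref{system} and the proof of Lemma~\ref{subdivide}, the nine
rules
\begin{gather*}
cc\to\e,\\
\begin{aligned}
d_1d_2d_3\,d_1d_2d_3&\to c\,d_1d_2d_3\,c, &\qquad
d_1d_2d_3\,c\,d_1d_2d_3&\to c,\\
d_2d_3\,c\,d_1d_2d_3\,c\,d_1&\to\e, &
d_3\,c\,d_1d_2d_3\,c\,d_1d_2&\to\e,
\end{aligned}
\end{gather*}
where $d\in\{a,b\}$, form a Church--Rosser system presenting $G*F_4$.

The finite subgroups $\langle a,c\rangle$ and $\langle b,c\rangle$ share
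$c$ and generate an infinite group. By Section~\ref{plain}, $G*F_4$ is not
plain. Thus the Madlener--Otto conjecture is false. By
Section~\ref{combings} closure under inverses cannot be dropped from
Theorem~\ref{main}(3) either.
\end{example}

The same method shows that, apart from a free factor, the conditions in
Theorem~\ref{necessary} are the only obstructions.

\begin{theorem}\label{stable}
For a finitely generated group $G$ the following are equivalent.
\begin{enumerate}
\item $G*F_r$ is presented by a Church--Rosser system for some $r\ge0$.
\item $G$ embeds in a group presented by a Church--Rosser system.
\item $G$ is virtually free, and no element of infinite order commutes
with a nontrivial element of finite order.
\end{enumerate}
\end{theorem}

\begin{proof}
Clearly (1) implies (2), and (2) implies (3) by Theorem~\ref{necessary}.
Assume (3). Finite groups are plain, so we may take $G$ to be infinite. By
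Lemmas~\ref{system} and~\ref{subdivide} it suffices to construct a network
for $G$.

By~\cite{KPS}, $G$ acts on a locally finite tree $T$ with finite vertex
stabilizers and finitely many orbits. Passing to a minimal invariant
subtree, we may assume $T$ has no leaves.

An element $g\ne1$ fixes only finitely many vertices. Otherwise it fixes
infinitely many distinct vertices $h_iv$ of one orbit. It then has finite
order, and the elements $h_i^{-1}gh_i$ all lie in the finite stabilizer of
$v$. So the centralizer of $g$ is infinite and meets a free subgroup of
finite index nontrivially, contrary to (3). The elements which fix a
vertex form finitely many conjugacy classes. Hence for some $k\ge1$ no
nontrivial element fixes more than $k$ vertices.

A \emph{window} is a reduced path $W=w_0\cdots w_k$ in $T$, and its
\emph{head} is $w_k$. The group $G$ acts freely on windows with finitely
many orbits. They are the vertices of our network, which has three kinds
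of edge.
\begin{itemize}
\item A \emph{shift} goes from $W$ to each window $w_1\cdots w_kv$.
\item A \emph{reversal} goes from $W$ to each window ending in
$w_kw_{k-1}$.
\item A \emph{jump} goes from $W$ to each other window with the same head.
\end{itemize}
Number the orbits of reversals $1,\ldots,\rho$, and put
$B=(\rho+1)(2k+1)$. A shift has length $B$, and a reversal in orbit $i$
has length $B+i$. A jump has length $(\rho+1)(2k-t)$, where $t<k$ is the
number of final edges which its two windows share. Shifts and reversals
are called moves. Moves can take the head from any window to any neighbor,
so the graph is strongly connected.

Call a path \emph{standard} if a reversal occurs only as its first edge
and a jump only as its last. We claim that any other path has a subpath of
two edges which is not shortest. Two consecutive jumps, or a move followed
by a reversal, return the head to its starting point. They can be replaced
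by at most one jump, which is shorter.

The remaining case is a jump $W\to V$ followed by a move $V\to V'$. Let
$v$ be the head of $V'$. If $v=w_{k-1}$, the reversal $W\to V'$ is
shorter. Otherwise shift $W$ to the window $W'$ with head $v$. Then $W'$
and $V'$ share more final edges than $W$ and $V$ do. This is clear if
$V\to V'$ is a shift, and if it is a reversal then $W$ and $V$ share no
final edge. So the shift to $W'$, followed if necessary by a jump to $V'$,
is shorter. The claim is proved.

Along a standard path the head traces a geodesic in $T$, and this geodesic
is determined by the ends of the path. Two standard paths with the same
ends therefore coincide unless they begin with different reversals. Those
reversals lie in different orbits, because $G$ acts freely. The lengths of
the two paths are then incongruent modulo $\rho+1$. This proves (i).

Finally let $P$ be a standard path which has more than $k+1$ edges and is
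not shortest. After $k$ moves $P$ and the shortest path with the same ends
are at the same window, namely the first $k$ edges traced by the head.
From there on they coincide. Hence the first $k$ edges of $P$ do not form
a shortest path, and (ii) holds with $K=k+1$.
\end{proof}

We do not know whether the free factor in Theorem~\ref{stable} is ever
needed.

\begin{question}
Is every group satisfying Theorem~\ref{stable}(3) itself presented by a
Church--Rosser system? In particular, is the amalgam $G$ of
Example~\ref{counter}?
\end{question}

\end{document}
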